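\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\pr}{\operatorname{prec}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{A short proof that Kakeya sets in $\RR^3$ have Assouad dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wang and Zahl proved that if a family of shaded tubes in $\RR^3$ does not cluster in convex sets, then its union nearly fills some ball, when viewed at a resolution much finer than the radius of that ball. It follows that Kakeya sets in $\RR^3$ have Assouad dimension 3. We give a short proof of their theorem by entropy.

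The only substantial result that we quote is the planar incidence estimate of Orponen and Shmerkin. We do not use the sticky Kakeya theorem, the multilinear Kakeya inequality, or any circular maximal estimate.
\end{abstract}

\section{Introduction}

A compact set $K\subset\RR^n$ is a Kakeya set if every direction is realized by a unit segment inside $K$. The Kakeya problem asks whether such a set must have dimension $n$. This paper concerns the case $n=3$ and the following notion of dimension.

\begin{defn}
The \emph{Assouad dimension} of a non-empty compact set $K\subset\RR^n$ is the infimum of the exponents $\beta$ with the following property: for some constant $C$ and all $0<\rho<r$, the part of $K$ in any ball of radius $r$ can be covered by $C(r/\rho)^\beta$ balls of radius $\rho$.
\end{defn}

We give a new proof of this result of Wang and Zahl \cite[Theorem 1.2]{WZ2}.

\begin{thm}\label{assouad}
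If $K\subset\RR^3$ is a Kakeya set, then its Assouad dimension is 3.
\end{thm}

As in \cite{WZ2}, the real content is a statement about tubes. Below, $N_\rho(E)$ is the $\rho$-neighborhood of $E$, and a $\delta$-tube is a set $N_\delta(I)$ with $I$ a unit segment.

\begin{thm}\label{main}
Given $\eps>0$, there are $\eta,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, and let $\tubes$ be a finite non-empty set of $\delta$-tubes in $B(0,1)\subset\RR^3$ such that
\[
\#\{T\in\tubes\colon T\subset W\}\le\delta^{-\eta}|W|(\#\tubes)\quad\text{for all convex }W\subset\RR^3.
\]
Let $Y(T)\subset T$ be measurable sets with $\sum_\tubes|Y(T)|\ge\delta^\eta\sum_\tubes|T|$. Then for some $\rho,r\in[\delta,1]$ with $\rho\le\delta^\eta r$ and some ball $B$ of radius $r$,
\[
\Big|B\cap N_\rho\Big(\bigcup_{T\in\tubes}Y(T)\Big)\Big|\ge(\rho/r)^\eps|B|.
\]
\end{thm}

\noindent\emph{Remarks}\\
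1. This is \cite[Theorem 1.5]{WZ2}, except that we have no need for the tubes to be essentially distinct. The other two results announced in the introduction of \cite{WZ2} (Theorem 1.4 and Corollary 1.7) are deduced from it in Section 8 of that paper.

\medskip
\noindent 2. The proof in \cite{WZ2} reduces Theorem \ref{main} to a generalized sticky Kakeya theorem, which is obtained by adapting the whole of \cite{WZ1}. That route involves multilinear Kakeya, a Lipschitz plane map, a $C^2$ slope function, the radial projection method of \cite{OSW} (which rests on \cite{OS}), and the maximal estimate of \cite{PYZ}. The proofs of the full conjecture in $\RR^3$ in \cite{WZ3,GWZ} take the same sticky theorem as an input, and the maximal estimate in \cite{OAI} takes \cite{GWZ} as an input, so these works do not shorten the route. OpenAI has also announced a proof of the local smoothing conjecture (see \cite{XW}), which implies the Kakeya set conjecture and hence Theorem \ref{assouad}. We have not studied that argument.

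\medskip
\noindent 3. Beyond Shannon's inequalities, we quote only Theorem \ref{OSthm}, an $\eps$-improved incidence bound for points and lines in the plane from \cite{OS}. It is used once. Some input that distinguishes $\RR$ from $\mathbb{C}$ is necessary, because of the Heisenberg group example of \cite{KLT}.

\subsection{Main ideas, and an outline of the argument}

We encode a counter-example as a random line $\ell$ together with a random point $(t,x,y)$ on it, and we measure everything by entropy, in units of $\log(1/\delta)$. In the limit $\delta\to0$ the losses from pigeonholing vanish, and extremal counter-examples satisfy exact identities. All of the $L^2$ arguments become instances of one inequality, Lemma \ref{twoPoints}.

In Sections \ref{extremalSec} and \ref{plankSec} we choose a counter-example with as many lines as possible and, subject to this, as few points as possible. We show that it is self-similar. Maximizing the number of lines, and enlarging planks until a contradiction appears, are ideas from \cite{WZ2}. Minimizing the number of points comes from \cite{WZ1}.

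In Section \ref{grainSec} we find grains. After one rescaling there is a slope $f$, with $\theta=(t,f)$ independent of $\ell$, such that $u=x+fy$ has dimension $s<1$ while $y$ has full dimension given $u$. This structure goes back to \cite{KLT,Tao,WZ1}. We obtain it from just two lines through a point. We never show that the lines through a point are coplanar, and we prove no regularity for $f$. It need not even be a function of $t$.

In Section \ref{projSec} we look at one line from two nearby values $\theta,\theta'$. To first order, $u'-u=(\theta'-\theta)\cdot(w,y)$, where $w$ is a component of the direction of $\ell$. Let $\omega$ be the dimension of the direction of $\theta'-\theta$. Kaufman's argument gives $\omega\le s$, and the radial projection argument of \cite{SW,OSW} gives $\omega\in\{0,1\}$. This pairing of the two arguments is taken from \cite{WZ1}. The main new step is Lemma \ref{noRelation}, a short computation showing that $u$ cannot determine any linear combination of $w$ and $y$. It yields $\omega\ge1-s$, which is a contradiction. This lemma replaces the construction of the $C^2$ slope function, the lower bound on its derivative, and the maximal estimate for curves.

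Our formalism also has precedents. Limiting entropies, and the comparison of two frames on one line, are used in \cite{OAI} for the maximal function problem. Conditionally independent copies are a standard device in information theory \cite{ZY}, and our calculus of dimensions resembles the coarse dimension of \cite{Hru}.

\section{Notation and basic tools}\label{toolSec}

We work along a sequence $\delta=\delta_n\to0$. For each $n$ we have a probability space with at most $\delta^{-C}$ points, where $C$ does not depend on $n$. A \emph{variable} is a sequence of functions on these spaces, and $n$ is suppressed. We write $A\lessapprox B$, or $A=O(B)$, if $|A|\le\delta^{-o(1)}B$ uniformly on the probability space, and $A\approx B$ if $A\lessapprox B\lessapprox A$. The symbol $\lesssim$ hides only a constant. Exponents such as $a,b,c$ never depend on $n$.

All variables with values in $\RR^k$ will have size $\lessapprox1$. For such a variable, $X_a$ denotes $X$ rounded towards zero to the grid $\delta^a\ZZ^k$. \emph{Subscripts on variables always mean rounding.}

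\subsection{Uniform variables}

\begin{defn}
A variable $X$ is \emph{uniform}, of \emph{dimension} $H(X)$, if it takes $\lessapprox\delta^{-H(X)}$ values and each has probability $\lessapprox\delta^{H(X)}$. A \emph{refinement} consists of passing to a subsequence and conditioning on an event of probability $\approx1$.
\end{defn}

A uniform variable stays uniform under refinement, with the same dimension. Any variable becomes uniform after a refinement, by dyadic pigeonholing of the probabilities of its values. The same holds for countably many variables at once: pigeonhole the first $k_n$ of them at stage $n$, with $k_n\to\infty$ slowly, and take a diagonal subsequence. If $X_a$ is uniform for all rational $a$, then it is uniform for all real $a$, by comparison with nearby rationals. The same is true of tuples of roundings.

\emph{Whenever we introduce variables, we refine so that they and their roundings are uniform, jointly with all earlier variables.} This never changes a dimension that has already been defined. In the same way, given $X\in\RR^k$ and $b>0$, we may assume that either $|X|\lessapprox\delta^b$, or $|X|\approx\delta^a$ for some $a\in[0,b)$.

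Shannon entropy lies between min-entropy and the logarithm of the number of values. Hence $H(X)$ is the limit of the Shannon entropy of $X$ divided by $\log(1/\delta)$, and the quantities
\[
H(X|B)=H(X,B)-H(B),\qquad I(X;Z|B)=H(X|B)-H(X|B,Z)
\]
are non-negative and obey the usual chain rules. If each value of $B$ is compatible with $\lessapprox\delta^{-a}$ values of $X$, then $H(X|B)\le a$.

We say $B$ \emph{determines} $X$ if $H(X|B)=0$, and that $X$ and $Z$ are \emph{independent given} $B$ if $I(X;Z|B)=0$. We will often use the following observation. Suppose $\Theta$ is independent of $\ell$ and determines $S$. Then $I(\Theta;\ell|S)=0$, and so
\begin{equation}\label{irrelevant}
H(X|\Theta,Z)=H(X|S,Z)\quad\text{whenever $(S,\ell)$ determines $X$ and $Z$.}
\end{equation}

For $X\in\RR^k$ and $a\le b$ we have $H(X_0)=H(X_a|X_b)=0$ and $H(X_b|X_a)\le k(b-a)$. Thus dimensions depend continuously on the exponents of rounding. Also, if $X$ is real and $H(X_b|B)=b$, then $H(X_a|B)=a$ for all $a\le b$. The \emph{precision} to which $B$ determines $X$, capped at $b$, is
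\[
\pr_b(X|B)=\max\{c\in[0,b]\colon H(X_c|B)=0\}.
\]

\subsection{Localization and copies}

We need two ways of changing the probability space. In both, the variables to be carried along are made uniform beforehand.

\paragraph{Localizing at $B$.} We can condition on a single value of $B$, of probability $\approx\delta^{H(B)}$, so that each of countably many variables $X$ becomes uniform of dimension $H(X|B)$. Indeed, fix $X$ and $\gamma>0$. With probability $1-o(1)$, the value of $B$ has probability at least $\delta^{H(B)+\gamma}$ and is compatible with at most $\delta^{-H(X|B)-\gamma}$ values of $X$. Now let $\gamma\to0$ slowly, and let the number of variables $X$ grow slowly.

\paragraph{Copying over $B$.} Discard the values of $B$ whose probability is less than half the average. Sample $B$, and then draw two points $\pi,\pi'$ of the probability space independently, conditioned on this value. Each variable $X=X(\pi)$ now has a \emph{copy} $X'=X(\pi')$ with the same law, and hence the same dimension in every later refinement. Each pair $(\pi,\pi')$ has probability $\lessapprox\delta^{2H(\pi)-H(B)}$, so $I(\pi;\pi'|B)=0$ in every later refinement. In other words, the copies are independent of the originals given $B$.

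We record two consequences. First, since $H(X_c|B)=H(X_c|B,X')$,
\begin{equation}\label{separation}
|X-X'|\lessapprox\delta^c\quad\Longrightarrow\quad B\text{ determines }X_c.
\end{equation}
Second, suppose $\Theta$ is independent of $\ell$ and determines $S$, and copy over $(\ell,S)$. Then $H(\Theta'|\Theta,\ell)=H(\Theta'|S,\ell)=H(\Theta'|S)$, and therefore
\begin{equation}\label{twoFrames}
(\Theta,\Theta')\text{ is independent of }\ell,\quad\text{and}\quad\Theta,\Theta'\text{ are independent given }S.
\end{equation}

\subsection{Two points determine a line}

The next lemma is an entropy form of the $L^2$ arguments of Kaufman \cite{Kau} and C\'ordoba \cite{Cor}. A relative in terms of Kolmogorov complexity appears in \cite{LS}. We write $\dir(e)=e/|e|$.

\begin{lem}\label{twoPoints}
Let $\beta,e\in\RR^2$ and $B$ be variables with $|e|\approx1$, and let $b>0$. Put $L=(e,(e\cdot\beta)_b)$ and $c=\pr_b(\beta|B,L)$. Then
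\begin{align}
I(\beta;L|B,\beta_c)&\ge H(\dir(e)_{b-c}|B,\beta),\label{tp1}\\
I(\beta;L|B)&\ge H(\beta_c|B)+H(\dir(e)_{b-c}|B,\beta).\label{tp2}
\end{align}
If $e$ and $\beta$ are independent given $B$, then the left sides equal $H((e\cdot\beta)_b|B,e,\beta_c)$ and $H((e\cdot\beta)_b|B,e)$ respectively.
\end{lem}

\begin{proof}
For \eqref{tp1} we may assume $c<b$. Copy over $(B,L,\beta_c)$. By \eqref{separation} and the choice of $c$, we have $|\beta-\beta'|\approx\delta^c$. Since $|e\cdot(\beta-\beta')|\lesssim\delta^b$, the pair $(\beta,\beta')$ determines $\dir(e)_{b-c}$. Hence
\begin{align*}
H(\dir(e)_{b-c}|B,\beta)\le I(\beta';L|B,\beta)&=H(\beta'|B,\beta)-H(\beta'|B,\beta,L)\\
&\le H(\beta|B,\beta_c)-H(\beta|B,\beta_c,L).
\end{align*}
This is \eqref{tp1}. Adding $I(\beta_c;L|B)=H(\beta_c|B)$ gives \eqref{tp2}. The last assertion is the chain rule.
\end{proof}

\begin{cor}\label{slope}
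Let $\tau,k,m$ be real variables, with $\tau$ independent of $(k,m)$ given $B$. Let $X=k+\tau m+O(\delta^b)$ and $c=\pr_b(m|B,\tau,X_b)$. Then
\begin{gather}
H(X_b|B,\tau,X_c)\ge H(X_b|B,\tau,k_c,m_c)\ge H(\tau_{b-c}|B),\label{sl1}\\
H(X_b|B,\tau)\ge H(k_c,m_c|B)+H(\tau_{b-c}|B).\label{sl2}
\end{gather}
\end{cor}

\begin{proof}
Take $\beta=(k,m)$ and $e=(1,\tau)$. The two definitions of $c$ agree, because $(\tau,X_b,m_j)$ determines $k_j$ for $j\le b$.
\end{proof}

\section{Extremal configurations}\label{extremalSec}

From here until Section \ref{finalSec} we assume that Theorem \ref{main} fails for $\eps=\sigma>0$. In this section we translate this assumption into the language of Section \ref{toolSec}, and select an extremal counter-example.

Points of $\RR^3$ are written $(t,z)$ with $z=(x,y)$. A line is a pair $\ell=(z^0,v)\in\RR^4$, where $z^0=(x^0,y^0)$ and $v=(p,q)$, and we write $\ell(t)=z^0+tv$. For $\rho\le r$, an \emph{$r\times\rho$ plank} is a set of lines of the form
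\[
\{\ell\colon|\ell-\ell^*|\le r,\ |\nu\cdot(\ell-\ell^*)|\le\rho\}.
\]
Here $\nu$ is $(1,f)$ or $(f,1)$ with $|f|\le1$, and $\nu\cdot\ell$ means $(\nu\cdot z^0,\nu\cdot v)$.

\begin{defn}
A \emph{configuration} is a pair of variables $\ell\in\delta\ZZ^4$, $t\in\delta\ZZ$ such that, with $z=\ell(t)$:
\begin{itemize}
\item[(C1)] $H(t|\ell)=1$.
\item[(C2)] Uniformly over all $r\times\rho$ planks with $\delta\le\rho\le r\le1$, the probability that $\ell$ lies in the plank is $\lessapprox r\rho$.
\item[(C3)] $H(z_b|t,z_a)\le(2-\sigma)(b-a)$ for all $0\le a\le b\le1$.
\end{itemize}
Its \emph{parameters} are $\alpha=H(\ell)$ and $d=H(z_1|t)$.
\end{defn}

The definition is symmetric in $x$ and $y$. By (C1), $t$ is independent of $\ell$, and $H(t_a|\ell)=a$ for $a\le1$.

\begin{lem}\label{exists}
A configuration exists.
\end{lem}

\begin{proof}
For each $n$, take a counter-example $(\tubes,Y)$ with $\eta=\delta_0=1/n$, and let $E=\bigcup_\tubes Y(T)$. At least $\frac12\delta^\eta(\#\tubes)$ tubes have $|Y(T)|\ge\frac12\delta^\eta|T|$. After permuting the axes, for a third of these the largest component of the direction is the $t$-component. Choose one such tube uniformly at random, and then a uniformly random point of $Y(T)$. Let $\ell$ be the axis of the tube and $t$ the first coordinate of the point, both rounded to scale $\delta$. The probability space is the set of pairs $(\ell,t)$.

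Given $\ell$, each value of $t$ has probability $\lessapprox\delta$. If we make $\ell$ uniform first, then each pair $(\ell,t)$ has probability $\lessapprox\delta^{H(\ell)+1}$, and (C1) follows. The tubes whose lines lie in an $r\times\rho$ plank are contained in a convex set of volume $\lesssim r\rho$, which gives (C2).

Finally, fix $a<b$. For large $n$ the conclusion of Theorem \ref{main} fails with $r=\delta^a$ and $\rho=\delta^b$. So inside any $\delta^a$-cube, $E$ meets $\lesssim\delta^{-(3-\sigma)(b-a)}$ grid cubes of side $\delta^b$. The point $(t,z)$ is at distance $\lesssim\delta$ from $E$, and hence $H(t_b,z_b|t_a,z_a)\le(3-\sigma)(b-a)$. Subtracting $H(t_b|t_a,z_a)\ge H(t_b|t_a,\ell)=b-a$ gives (C3).
\end{proof}

\begin{lem}\label{compact}
The set of parameters $(\alpha,d)$ of configurations is compact.
\end{lem}

\begin{proof}
The set is bounded. Take a sequence of configurations whose parameters converge, and list the variables $\ell$, $t$, $(\ell,t)$, and $(t,z_a)$ for rational $a\in[0,1]$. Passing to a subsequence, we may assume that the dimension of each of these converges. From the $k$-th configuration, select a term so late that $\delta\le1/k$, and that the factors $\delta^{-o(1)}$ in the bounds on $|\ell|$ and $|t|$, in (C2), and in the uniformity of the first $k$ listed variables are at most $\delta^{-1/k}$. The selected laws of $(\ell,t)$ form a configuration with the limiting parameters.
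\end{proof}

We call a configuration \emph{extremal} if $\alpha$ is as large as possible, and $d$ is as small as possible for this $\alpha$. By Lemmas \ref{exists} and \ref{compact}, there is an extremal configuration.

\section{Planks and multi-scale structure}\label{plankSec}

The aim of this section is to show that extremal configurations are self-similar.

\begin{prop}\label{selfSimilar}
In an extremal configuration we have $\alpha\ge2>d$, and for $0\le a\le b\le1$,
\begin{gather}
H(\ell_a)=\alpha a,\qquad H(z_b|t,z_a)=H(z_b|t,\ell_a)=d(b-a),\label{ss1}\\
H(\ell_a|t,z_1)=H(\ell_a|t,z_a)=(\alpha-d)a.\label{ss2}
\end{gather}
\end{prop}

We will compare a configuration with its own rescalings. The only difficulty is to show that these still satisfy (C2).

\subsection{Planks contain few lines}

Given a variable $f\in[-1,1]$, we put
\[
u=x+fy,\qquad u^0=x^0+fy^0,\qquad w=p+fq,
\]
so that $u=u^0+tw$. For $0\le a\le b\le1$, the variable $P(f;a,b)=(f,\ell_a,u^0_b,w_b)$ records the $\delta^a\times\delta^b$ plank of slope $f$ around $\ell$. By (C2),
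\begin{equation}\label{wolff}
H(P(f;a,b))\ge a+b.
\end{equation}
Taking $f=0$ and $a=b$ gives $H(\ell_a)\ge2a$.

The next lemma corresponds to Sections 4.1 and 4.2 of \cite{WZ2}. A plank with too many lines contains a plank that is filled by its lines. We take the widest filled plank of the same shape, and show that it is determined by a typical one of its points. This leaves too few planks for \eqref{wolff}.

\begin{lem}\label{plank}
In any configuration, let $f\in[-1,1]$ be a function of $\ell$, and let $0\le a\le b\le1$. Then $H(\ell_b|P(f;a,b))\le b-a$.
\end{lem}

\begin{proof}
{\bf Step 1: Finding a full plank.}
Suppose not. Let $Q=P(f;a,b)$ and $c=\pr_b(q|Q,t,y_b)$. If $c=b$, then $(Q,t,y_b)$ determines $\ell_b$, so $H(\ell_b|Q)=H(\ell_b|Q,t)\le H(y_b|Q,t)\le b-a$, contrary to our assumption. Thus $\lambda=b-c$ is positive. Applying \eqref{sl1} to $y=y^0+tq$ gives
\[
H(y_b|Q,t,y^0_c,q_c)\ge\lambda.
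\]
The variable $(Q,y^0_c,q_c)$ determines $P(f_\lambda;c,b)$, because replacing $f$ by $f_\lambda$ changes $(u^0,w)$ by $(f_\lambda-f)(y^0,q)$.

From now on we replace $f$ by $f_\lambda$. For $0\le j\le1-\lambda$ write $P^j=P(f;j,j+\lambda)$, and call $P^j$ \emph{full} if $H(y_{j+\lambda}|t,P^j)=\lambda$, which is the largest possible value. We have shown that some $P^j$ is full. We discard the old meanings of $a,b,c$, and define
\[
a=\min\{j\colon P^j\text{ is full}\},\qquad b=a+\lambda,\qquad c=\pr_a(v|t,z_b).
\]
The minimum exists by continuity.

\medskip
\noindent{\bf Step 2: The point $(t,z_b)$ determines $P^c$.}
Let $t^*=t_{a-c}$, $z^*=\ell(t^*)_a$, and $B=(t^*,z^*,v_c)$. Each of $(t,z_b)$ and $(t^*,P^a)$ determines $B$. Introduce the bounded local coordinates
\[
\hat t=\delta^{c-a}(t-t^*),\qquad(\hat x,\hat y)=\delta^{-a}\big(z-z^*-(t-t^*)v_c\big).
\]
They satisfy
\begin{equation}\label{localPlane}
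\hat x=k+m\hat t-f\hat y,\quad\text{where}\quad k=\delta^{-a}(1,f)\cdot(\ell(t^*)-z^*),\quad m=\delta^{-c}(1,f)\cdot(v-v_c).
\end{equation}
Note that $(t^*,P^a)$ determines $k_\lambda$, $m_\lambda$, and $f$.

Since $P^a$ is full, $H(\hat y_\lambda|t,P^a)=\lambda$, and so $\hat y_\lambda$ is independent of $(t,P^a)$. Together with (C1), this shows that $\hat t$, $\hat y_\lambda$, and $P^a$ are mutually independent given $t^*$, and that $H(\hat t_j|t^*)=H(\hat y_j|t^*)=j$ for $j\le\lambda$.

For $0\le j<\lambda$ we have
\begin{align*}
H(\hat x_\lambda,\hat y_\lambda|B,\hat t,\hat x_j,\hat y_j)&\le H(z_b|t,z_{a+j})\le(2-\sigma)(\lambda-j),\\
H(\hat y_\lambda|B,\hat t,\hat x_j,\hat y_j)&\ge H(\hat y_\lambda|t,P^a,\hat y_j)=\lambda-j.
\end{align*}
Subtracting, we obtain
\begin{equation}\label{deficient}
H(\hat x_\lambda|B,\hat t,\hat y_\lambda,\hat x_j)<\lambda-j\qquad(0\le j<\lambda).
\end{equation}
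Now round $k,m,\hat y$ in \eqref{localPlane} to precision $\lambda$, and apply \eqref{sl1} at that precision twice:
\begin{itemize}
\item with $\tau=\hat y_\lambda$ and slope $-f$, conditioning on $(B,\hat t)$;
\item with $\tau=\hat t$ and slope $m_\lambda$, conditioning on $(B,\hat y_\lambda)$.
\end{itemize}
In either case, if $(B,\hat t,\hat y_\lambda,\hat x_\lambda)$ determined the slope only to some precision $j<\lambda$, then \eqref{sl1} would contradict \eqref{deficient}. Hence $(t,z_b)$ determines $f$ and $m_\lambda$. It therefore determines $w_{c+\lambda}$, and then $u^0=u-tw$ to the same precision. It also determines $v_c$, and so $\ell_c$. This proves the claim.

\medskip
\noindent{\bf Step 3: A contradiction.}
If $c=a$, then Step 2, (C3), and the fullness of $P^a$ give
\[
H(P^a)=H(P^a|t)=H(z_b|t)-H(z_b|t,P^a)\le(2-\sigma)b-\lambda<a+b,
\]
which contradicts \eqref{wolff}.

If $c<a$, then $\pr_{c+\lambda}(q|P^c,t,y_{c+\lambda})=c$. Indeed, if this precision were larger, then by Step 2 the point $(t,z_b)$ would determine both $q$ and $p=w-fq$ to a precision greater than $c$. So \eqref{sl1}, applied to $y=y^0+tq$, gives $H(y_{c+\lambda}|t,P^c)\ge\lambda$. Thus $P^c$ is full, which contradicts the minimality of $a$.
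\end{proof}

\subsection{Rescaling a configuration}

Write $h(a)=H(\ell_a)$. Lemma \ref{plank} lets us check (C2) for a rescaling by looking only at $h$. The greedy selection in the proof is of the kind used in \cite[Section 4]{GWZ}.

\begin{lem}\label{zoom}
In any configuration, let $0\le a<b\le1$, and suppose $h(j)-h(a)\ge2(j-a)$ for all $j\in[a,b]$. After a refinement and a localization at $\ell_a$, the variables
\[
\tilde\ell=\big(\delta^{-a}(\ell-\ell_a)\big)_{b-a},\qquad\tilde t=t_{b-a}
\]
form a configuration at scale $\tilde\delta=\delta^{b-a}$, with parameters
\[
\tilde\alpha=\frac{h(b)-h(a)}{b-a},\qquad\tilde d=\frac{H(z_b|t,\ell_a)}{b-a}.
\]
\end{lem}

\begin{proof}
Fix $\gamma>0$. As long as there is an $r\times\rho$ plank, with $\delta^b\le\rho\le r\le\delta^a$, whose surviving lines have total probability at least $\delta^{h(a)-2a-\gamma}r\rho$, delete those lines. We claim that for large $n$ at most half of the probability is deleted.

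If not, refine to the deleted lines, and let $Q$ be the plank with which $\ell$ was deleted. Refining further, and exchanging $x$ and $y$ if necessary, we may assume that $Q$ has $\nu=(1,f)$, $r\approx\delta^i$, and $\rho\approx\delta^j$, where $a\le i\le j\le b$. The deleted sets are disjoint, so $H(Q)\le h(a)-2a-\gamma+i+j$. Since $Q$ determines $P(f;i,j)$, Lemma \ref{plank} gives
\[
h(j)\le H(Q)+j-i\le h(a)+2(j-a)-\gamma.
\]
This contradicts the hypothesis, and proves the claim.

Let $\gamma\to0$ slowly, and refine to the surviving lines. Each plank as above now has probability $\lessapprox\delta^{h(a)-2a}r\rho$. Localizing at $\ell_a$ multiplies probabilities by $\lessapprox\delta^{-h(a)}$, so $\tilde\ell$ satisfies (C2). After localizing, $t$ is still independent of $\ell$, with $H(t)=1$, and
\begin{equation}\label{rescaledPoint}
\tilde\ell(\tilde t)=\delta^{-a}\big(z-\ell_a(t)\big)+O(\tilde\delta).
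\end{equation}
By \eqref{irrelevant}, we may condition on $t$ in place of $\tilde t$ when computing dimensions of $\tilde\ell(\tilde t)$. Passing from $\delta$ to $\tilde\delta$ divides all dimensions by $b-a$. This gives (C1), (C3), and the stated parameters.
\end{proof}

\subsection{Proof of Proposition \ref{selfSimilar}}

\begin{proof}
We know that $h(a)\ge2a$, so $\alpha\ge2$, while $d\le2-\sigma$ by (C3). Lemma \ref{zoom} applies to each interval $[0,a]$, and the maximality of $\alpha$ gives $h(a)\le\alpha a$. Suppose that $h(a)-\alpha a$ has a negative minimum, attained at $a\in(0,1)$. Then $h(j)-h(a)\ge\alpha(j-a)$ for $j\ge a$. So Lemma \ref{zoom} applies to $[a,1]$ and gives $\tilde\alpha>\alpha$, which is impossible. Hence $h(a)=\alpha a$.

Lemma \ref{zoom} now applies to every interval $[a,b]$, with $\tilde\alpha=\alpha$. By the minimality of $d$,
\[
H(z_b|t,z_a)\ge H(z_b|t,\ell_a)\ge d(b-a).
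\]
When we sum this over the intervals $[0,a]$, $[a,b]$, and $[b,1]$, both outer terms add up to $d$. So equality holds throughout, and \eqref{ss1} follows. Finally, $I(\ell_a;z_1|t,z_a)=H(z_1|t,z_a)-H(z_1|t,\ell_a)=0$ and $H(\ell_a|t,z_a)=H(\ell_a)-H(z_a|t)$. These give \eqref{ss2}.
\end{proof}

\section{Grains}\label{grainSec}

In this section we show that, after rescaling, the horizontal slices of an extremal configuration consist of long segments. Condition (G2) below expresses this. Recall that $u=x+fy$.

\begin{defn}
Let $s\in[0,1)$. A \emph{grain frame of dimension $s$} for a configuration $(\ell,t)$ is a variable $\theta=(t,f)$, independent of $\ell$ and with $|f|\le1$, such that for $0\le a\le b\le1$:
\begin{itemize}
\item[(G1)] $H(u_b|\theta,u_a)=H(u_b|\theta,\ell_a)=s(b-a)$.
\item[(G2)] $H(y_a|\theta,u_1)=a$.
\item[(G3)] $H(v_a|\theta,z_1)>0$ if $a>0$.
\end{itemize}
\end{defn}

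By \eqref{irrelevant}, these conditions remain true if we condition on any $\Theta$ that determines $\theta$ and is independent of $\ell$. We use this freely.

\begin{prop}\label{grains}
Some configuration has a grain frame.
\end{prop}

\begin{proof}
{\bf Step 1: A second line through the point.}
Start from an extremal configuration, and abbreviate $X_{1/2}$ to $\bar X$. Copy over $(t,z_1)$. By \eqref{ss2}, $(t,z_1)$ does not determine $v$ to any positive precision, so $|v-v'|\approx1$ by \eqref{separation}. Refining, and exchanging $x$ and $y$ if necessary, we may assume $|\bar q-\bar q'|\ge|\bar p-\bar p'|$. Define $f\in[-1,1]$ by
\[
(1,f)\cdot\bar v=(1,f)\cdot\bar v'.
\]
Using the independence of the copy, then \eqref{ss2}, and then \eqref{irrelevant}, we find
\[
H(\bar\ell'|\ell,t)=H(\bar\ell'|t,z_1)=H(\bar\ell'|t,\bar z')=H(\bar\ell'|\bar t,\bar z')\ge H(\bar\ell'|\bar\ell,\bar t).
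\]
The last step holds because $(\bar\ell,\bar t)$ determines $\bar z'$. Thus $\bar\ell'$ is independent of $(\ell,t)$ given $(\bar\ell,\bar t)$. With $N=(\bar t,\bar\ell,\bar\ell')$, this and (C1) give
\begin{equation}\label{sideInfo}
H(t|N,\ell)=\tfrac12,\qquad I(\ell;t,\bar\ell'|\bar\ell)=0.
\end{equation}
The same argument with the lines exchanged gives $H(t|N,\ell')=\frac12$.

\medskip
\noindent{\bf Step 2: The point moves freely along both lines.}
Define coordinates $\xi,\zeta,\chi$ by
\[
(t,z)=\xi\,(1,\bar v)+\zeta\,(1,\bar v')+\chi\,(0,1,0).
\]
This basis is a function of $N$, and its determinant has size $|\bar q-\bar q'|\approx1$. We have $t=\xi+\zeta$ and $u=t\,(1,f)\cdot\bar v+\chi$. Since
\[
(t,z)=(\bar t,\ell(\bar t))+(t-\bar t)(1,\bar v)+O(\delta),
\]
the pair $(N,\ell)$ determines $\zeta_1$ and $\chi_1$. Similarly, $(N,\ell')$ determines $\xi_1$ and $\chi_1$. Hence
\[
H(t,z_1|N,\chi_1)=H(\xi_1|N,\zeta_1,\chi_1)+H(\zeta_1|N,\chi_1)\ge H(t|N,\ell)+H(t|N,\ell')=1.
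\]
As $H(t|N)\le\frac12$, we conclude that
\begin{equation}\label{localGrain}
H(y_1|\bar\ell,t,f,u_1)\ge H(y_1|N,t,u_1)=H(z_1|N,t,\chi_1)\ge\tfrac12.
\end{equation}

\medskip
\noindent{\bf Step 3: Rescaling.}
Apply Lemma \ref{zoom} to the interval $[\frac12,1]$, carrying the variable $f$ along. By \eqref{ss1}, the new configuration is again extremal. By \eqref{sideInfo}, $(t,f)$ is independent of $\ell$ after the localization at $\bar\ell$. So \eqref{irrelevant} lets us condition on $(\tilde t,f)$ in place of $(t,f)$.

We now drop the tildes, and write $\theta=(t,f)$. In view of \eqref{rescaledPoint}, the bound \eqref{localGrain} becomes $H(y_1|\theta,u_1)=1$, which gives (G2). By \eqref{irrelevant}, Proposition \ref{selfSimilar} holds with $\theta$ in place of $t$. Since $(t,z_1,v_a)$ determines $\ell_a$, \eqref{ss2} gives (G3).

Let $s=d-1$. Then $H(u_a|\theta)=H(z_a|\theta)-H(y_a|\theta,u_a)=sa$, so $0\le s<1$. Finally,
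\[
s(b-a)=H(u_b|\theta,u_a)\ge H(u_b|\theta,\ell_a)\ge H(z_b|\theta,\ell_a)-(b-a)=s(b-a),
\]
which is (G1).
\end{proof}

\section{Twisted projections in two frames}\label{projSec}

This section proves the following result, which contradicts Proposition \ref{grains}.

\begin{prop}\label{noGrains}
No configuration has a grain frame.
\end{prop}

We will compare two frames $\theta=(t,f)$ and $\theta'=(t+\Delta t,f+\Delta f)$ on the same line $\ell$. Direct substitution gives
\begin{equation}\label{change}
y'=y+q\,\Delta t,\qquad w'=w+q\,\Delta f,\qquad u'=u+w\,\Delta t+y\,\Delta f+q\,\Delta t\,\Delta f.
\end{equation}
We write $\beta=(w,y)$ for the vector of first-order coefficients in the last formula.

\subsection{There is no linear relation between $w$ and $y$}

We first show that $u$ does not determine any component of $\beta$. To see why, suppose that $u$ determines $m=w+gy$. This forces $\Delta f$ to be close to $g\,\Delta t$. Now consider the lines through a fixed point, which are distinguished by $q$. In a nearby frame their values of $u'$ agree to second order, while their values of $m'$ vary like $2q\,\Delta f$. So $u'$ cannot determine $m'$, unless $f$ is constant. A constant $f$ is ruled out by \eqref{wolff}.

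\begin{lem}\label{noRelation}
Let $\theta$ be a grain frame. Let $\Theta$ be independent of $\ell$, and suppose it determines $\theta$ and a unit vector $e\in\RR^2$. Then $H((e\cdot\beta)_c|\Theta,u_1)>0$ for every $c>0$.
\end{lem}

\begin{proof}
Suppose that $(\Theta,u_1)$ determines $(e\cdot\beta)_c$. We may assume $c\le\frac12$. The first coordinate of $e$ has size $\approx1$, since otherwise $y$ would be determined to a positive precision, contrary to (G2). Dividing by this coordinate, we see that $(\Theta,u_1)$ determines $m_c$, where $m=w+gy$, and $g=O(1)$ is determined by $\Theta$.

By (G1), $I(\ell_j;u_1|\Theta,u_j)=0$. Since $(\Theta,\ell_j)$ determines $m_j$, it follows that
\begin{equation}\label{lipschitz}
(\Theta,u_j)\text{ determines }m_j\qquad(0\le j\le c).
\end{equation}

Fix $a\in(0,c]$ and copy over $(\ell,t_a)$. Then $|\Delta t|\lesssim\delta^a$, and $\Xi=(\Theta,\Theta')$ is independent of $\ell$ by \eqref{twoFrames}. In Steps 1 and 2 we prove that
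\begin{equation}\label{flat}
|\Delta f|\lessapprox\delta^c.
\end{equation}
Suppose instead that $|\Delta f|\approx\delta^\phi$ with $\phi<c$, and let $b=a+\phi\le1$.

\medskip
\noindent{\bf Step 1: Comparing $\Delta f$ with $g\,\Delta t$.}
Let $D=\Delta f-g\,\Delta t$. By \eqref{change},
\[
u'=u+m\,\Delta t+Dy+O(\delta^b),
\]
so $(\Xi,u_1)$ determines $(u'-Dy)_b$. Suppose $|D|\approx\delta^\psi$ with $\psi<b$. Then $(\Xi,u_1)$ determines $u'_\psi$, and (G2) and (G1) give
\[
b-\psi=H(y_{b-\psi}|\Xi,u_1)=H(u'_b|\Xi,u_1)\le H(u'_b|\theta',u'_\psi)=s(b-\psi).
\]
This is impossible, since $s<1$. Hence $|D|\lessapprox\delta^b$, and $(\Xi,u_1)$ determines $u'_b$. Exchanging the two frames, we also get $|\Delta f-g'\Delta t|\lessapprox\delta^b$.

\medskip
\noindent{\bf Step 2: The point determines the direction.}
Let $j=\min(b,c)$, so that $j>\phi$. By Step 1 and \eqref{lipschitz} for the copy, $(\Xi,z_1)$ determines $m'_j$. It also determines $y_j$ and $m_j$, and hence $w_j$. On the other hand, \eqref{change} gives
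\[
m'=w+g'y+(\Delta f+g'\Delta t)\,q.
\]
The coefficient of $q$ is $2\Delta f+O(\delta^b)$, which has size $\approx\delta^\phi$. Thus $(\Xi,z_1)$ determines $q$, and also $p=w-fq$, to precision $j-\phi>0$. This contradicts (G3), and \eqref{flat} follows.

\medskip
\noindent{\bf Step 3: The slope cannot be constant.}
By \eqref{flat} and \eqref{separation}, $(\ell,t_a)$ determines $f_c$. So $H(f_c)=H(f_c|\ell)\le a$. Since $a$ was arbitrary, $H(f_c)=0$.

Write $u=k+t\mu+O(\delta^c)$, where $k=x^0+f_cy^0$ and $\mu=p+f_cq$. Applying \eqref{wolff} to $P(f_c;0,i)$ gives $H(k_i,\mu_i|f_c)\ge i$ for all $i\le c$. By (G1), \eqref{irrelevant}, and \eqref{sl2}, there is $i\in[0,c]$ with
\[
sc=H(u_c|\theta)=H(u_c|f_c,t)\ge H(k_i,\mu_i|f_c)+H(t_{c-i}|f_c)\ge c.
\]
This contradicts $s<1$.
\end{proof}

\subsection{Radial projections}

Here is the one result that we quote. It is the case of \cite[Theorem 1.3]{OS} in which the set of points is one-dimensional. It is stated there for dyadic squares and tubes. The passage to points and lines affects only constants, which are absorbed by decreasing $\eps$.

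\begin{thm}[Orponen--Shmerkin]\label{OSthm}
For each $\omega\in(0,1)$ there is $\eps>0$ such that the following is true for all small $\rho>0$. Let $\mathcal P\subset[-1,1]^2$ be a non-empty $\rho$-separated set, with at most $\rho^{-\eps}r(\#\mathcal P)$ points in each disc of radius $r\ge\rho$. For each $P\in\mathcal P$, let $\mathcal L(P)$ be a non-empty set of lines through $P$ with $\rho$-separated directions, with at most $\rho^{-\eps}r^\omega(\#\mathcal L(P))$ directions in each arc of length $r\ge\rho$. Then $\bigcup_P\mathcal L(P)$ contains at least $\rho^{-2\omega-\eps}$ lines that are $\rho$-separated.
\end{thm}

The next lemma is the bootstrapping argument of \cite{SW,OSW}, written in terms of entropy.

\begin{lem}\label{radial}
Let $\lambda>0$, and let $\zeta,\zeta'\in[-1,1]^2$ be independent given $B$, with $|\zeta-\zeta'|\approx1$. Suppose that $H(\zeta_\kappa|B)\ge\kappa$ and $H(\zeta'_\kappa|B)\ge\kappa$ for all $\kappa\le\lambda$. Let $e=\dir(\zeta'-\zeta)$. Then
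\[
\omega=\inf_{0<\kappa\le\lambda}H(e_\kappa|B,\zeta)/\kappa
\]
is either $0$ or $1$.
\end{lem}

\begin{proof}
After localizing at $B$, we may omit $B$. Clearly $0\le\omega\le1$. Suppose $0<\omega<1$, take $\eps$ from Theorem \ref{OSthm}, and choose $\kappa\in(0,\lambda]$ with $H(e_\kappa|\zeta)<(\omega+\eps/2)\kappa$.

Let $\nu$ be $e_\kappa$ rotated by a right angle, and let $L=(\nu,(\nu\cdot\zeta')_\kappa)$. This variable records the line through $\zeta$ and $\zeta'$ at scale $\rho=\delta^\kappa$. Given either of the two points, $L$ and $e_\kappa$ determine each other. By \eqref{tp2}, for some $c\in[0,\kappa]$,
\[
I(\zeta';L)\ge c+H(e_{\kappa-c}|\zeta')\ge H(e_\kappa|\zeta')=H(L|\zeta').
\]
By independence, $I(\zeta';L)\le I(\zeta';L|\zeta)\le H(L|\zeta)$. Therefore
\begin{equation}\label{fewLines}
H(L)=I(\zeta';L)+H(L|\zeta')\le2H(L|\zeta)<(2\omega+\eps)\kappa.
\end{equation}

Discard the values of $\zeta$ whose probability is less than half the average. For each $j\le\kappa$, a disc of radius $\delta^j$ contains $\zeta$ with probability $\lessapprox\delta^j$. Conditioned on any value of $\zeta$, an arc of length $\delta^j$ contains $e$ with probability $\lessapprox\delta^{H(e_j|\zeta)}\le\delta^{\omega j}$. Using a fine finite grid of exponents $j$, these bounds hold for all $j\le\kappa$ at once, with constant $\rho^{-\eps/2}$.

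Dyadically pigeonhole the masses of the $\rho$-squares, and pick one value of $\zeta$ in each selected square. For each chosen value, do the same with the conditional masses of the $\rho$-arcs. After thinning by a constant factor, we obtain sets $\mathcal P$ and $\mathcal L(P)$ as in Theorem \ref{OSthm}. Each of their lines is at distance $\lesssim\rho$ from a value of $L$. Hence $H(L)\ge(2\omega+\eps)\kappa$, which contradicts \eqref{fewLines}.
\end{proof}

\subsection{Proof of Proposition \ref{noGrains}}

\begin{proof}
{\bf Step 1: Choosing the two frames.}
Suppose $\theta$ is a grain frame of dimension $s$. We claim that there are $a\in(0,1)$ and $0<\lambda\le\min(a,1-a)$ with
\begin{equation}\label{frostman}
H(\theta_{a+\kappa}|\theta_a)\ge\kappa\qquad(0\le\kappa\le\lambda).
\end{equation}
Indeed, $F(j)=H(\theta_j)-j$ is continuous on $[0,1]$, vanishes at $0$, and is non-negative by (C1). If $F$ vanishes identically, take $a=\lambda=\frac12$. Otherwise choose $j$ with $F(j)>0$, let $a$ be the last point of $[0,j]$ where $F$ equals $F(j)/2$, and take $\lambda=\min(a,j-a)$.

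Copy over $(\ell,\theta_a)$. By \eqref{twoFrames}, $\Theta=(\theta,\theta')$ is independent of $\ell$, and $\theta,\theta'$ are independent given $\theta_a$. Write $\theta'-\theta=\tau e$, with $\tau\ge0$ and $|e|=1$. By \eqref{frostman} and \eqref{separation}, $\tau\approx\delta^a$. Now \eqref{change} says that
\begin{equation}\label{firstOrder}
u'=u+\tau\,e\cdot\beta+O(\delta^{2a}),\qquad\beta'=\beta+O(\delta^a).
\end{equation}
Let
\[
\omega=\inf_{0<\kappa\le\lambda}H(e_\kappa|\theta)/\kappa.
\]
Lemma \ref{radial}, with $B=\theta_a$ and $\zeta=\delta^{-a}(\theta-\theta_a)$, shows that $\omega\in\{0,1\}$. We will prove that $1-s\le\omega\le s$. Since $s<1$, this is a contradiction.

\medskip
\noindent{\bf Step 2: $\omega\le s$.}
Let $B=(\theta,u_1)$. Since $\theta'$ is independent of $\ell$ given $\theta$, the vector $e$ is independent of $(\beta,u_1)$ given $\theta$. By \eqref{tp2} and (G2), for some $c\in[0,\lambda]$,
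\[
H((e\cdot\beta)_\lambda|B,e)\ge H(\beta_c|B)+H(e_{\lambda-c}|\theta)\ge c+\omega(\lambda-c)\ge\omega\lambda.
\]
By \eqref{irrelevant}, \eqref{firstOrder}, and (G1), the left side equals
\[
H((e\cdot\beta)_\lambda|\Theta,u_1)=H(u'_{a+\lambda}|\Theta,u_1)\le H(u'_{a+\lambda}|\theta',u'_a)=s\lambda.
\]

\medskip
\noindent{\bf Step 3: $\omega\ge1-s$.}
Fix $\kappa\in(0,\lambda]$, and let $b=a+\kappa$, $B=(\theta,e_\kappa,u_a)$, and $m=e_\kappa\cdot\beta$. Then $u'=u+\tau m+O(\delta^b)$, and $\tau$ is independent of $(u,m)$ given $B$.

The variable $(B,\tau,u'_b)$ is determined by $(\Theta,u'_1)$, and $m=e\cdot\beta'+O(\delta^\kappa)$. So Lemma \ref{noRelation}, applied to the grain frame $\theta'$, shows that $\pr_b(m|B,\tau,u'_b)=0$. By \eqref{sl2},
\[
H(u'_b|B,\tau)\ge H(\tau_b|B)=H(\tau_b|\theta,e_\kappa)\ge H(\theta'_b|\theta)-H(e_\kappa|\theta)\ge\kappa-H(e_\kappa|\theta).
\]
Here we used the fact that $(\theta,e_\kappa,\tau_b)$ determines $\theta'_b$, and then \eqref{frostman}. On the other hand, \eqref{irrelevant} with $S=(\theta,e_\kappa,\tau)$ gives
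\[
H(u'_b|B,\tau)=H(u'_b|\Theta,u_a)=H(u'_b|\Theta,u'_a)=s\kappa.
\]
Thus $H(e_\kappa|\theta)\ge(1-s)\kappa$ for every $\kappa\in(0,\lambda]$, as required.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{assouad}}\label{finalSec}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails for some $\eps=\sigma>0$, then Proposition \ref{grains} produces a configuration with a grain frame. Proposition \ref{noGrains} says that there is none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{assouad}]
Suppose that $K$ has Assouad dimension less than $3-2\eps$ for some $\eps>0$, and take $\eta$ from Theorem \ref{main}. Implicit constants may now depend on $K$ and $\eps$. For small $\delta$, pigeonholing gives $\gtrsim\delta^{-2}$ unit segments in $K$ that have $\delta$-separated directions and midpoints in a common ball of radius $\frac14$. Translate this ball to the origin, and let $\tubes$ consist of the $\delta$-neighborhoods of the segments.

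Suppose a convex set $W$ contains $M$ of these tubes. Then $W-W$ contains their translates centered at the origin, and these have bounded overlap outside $B(0,\frac14)$. So $M\delta^2\lesssim|W-W|\lesssim|W|$, that is, $M\lesssim|W|(\#\tubes)$.

Theorem \ref{main} therefore applies with $Y(T)=T$, once $\delta$ is small. It gives $\rho,r\in[\delta,1]$ with $\rho\le\delta^\eta r$, and a ball $B$ of radius $r$, such that
\[
(\rho/r)^\eps|B|\le|B\cap N_{2\rho}(K)|\lesssim(r/\rho)^{3-2\eps}\rho^3\lesssim(\rho/r)^{2\eps}|B|.
\]
Hence $1\lesssim\delta^{\eta\eps}$, which is false for small $\delta$.
\end{proof}

\end{document}
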